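\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bS}{\mathbf S^1}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\Leb}{Leb}

\title[Quasi-periodically forced quadratic maps]
{Physical measures for quasi-periodically forced quadratic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quadratic maps driven by a Diophantine rotation,
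$(\theta,x)\mapsto(\theta+\omega,\,a+\alpha\Phi(\theta)-x^2)$.
For Lebesgue almost every non-regular parameter $a$, and for every
Misiurewicz parameter $a<2$, we prove that a prevalent real analytic
forcing $\Phi$ has the following property. For all small $\alpha>0$ the
Lyapunov exponent along the fibers is positive almost everywhere, and
almost every orbit is described by a single absolutely continuous
invariant probability measure. The conclusion holds on an open set of
pairs $(a,\alpha)$. The measure and the exponent converge to those of
the unforced map as $\alpha\to0$.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of smooth ergodic theory is to decide whether a system which
expands on most of its phase space, and folds on the rest, has positive
Lyapunov exponents along most orbits. For the quadratic family
$x\mapsto a-x^2$ the answer depends delicately on the parameter. The
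\emph{regular} parameters, those with an attracting cycle, are dense
\cite{GS,Ly}. The parameters with a positive exponent and an absolutely
continuous invariant measure have positive Lebesgue measure, by the work
of Jakobson \cite{Ja} and of Benedicks and Carleson \cite{BC}. By Avila
and Moreira \cite{AM1} they include almost every non-regular parameter.

External forcing can make chaotic behavior robust. This is well
understood for independent noise, see \cite{BY,BV,Sh}. For deterministic
forcing it was discovered by Viana \cite{Vi}. He obtained positive
exponents almost everywhere for
\begin{equation}\label{eq:skew}
(\theta,x)\mapsto\big(g(\theta),\,a+\alpha\Phi(\theta)-x^2\big)
\end{equation}
when $g(\theta)=d\theta$ with $d\ge16$, $\Phi(\theta)=\sin2\pi\theta$,
$\alpha$ is small and the critical point of $a-x^2$ is strictly
preperiodic. His result was extended to weaker expansion in the base
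\cite{BST,Sc} and to other forcing functions \cite{HS}. The ergodic
theory of these maps has been developed in detail, see e.g.
\cite{Al,Go,DL}. In all these works the base has positive entropy, and it
supplies the randomness which keeps orbits away from the critical set.

An irrational rotation $g(\theta)=\theta+\omega$ supplies no such
randomness. In this case \eqref{eq:skew} is the \emph{quasi-periodically
forced quadratic map}, in which chaos has been observed numerically since
the 1980's, see \cite{Ka,FKP}. Among the rigorous results, Bjerkl\"ov
\cite{Bj} constructed strange attractors with \emph{negative} exponent in
a forced quadratic family. Bjerkl\"ov and Eliasson \cite{BE} obtained
positive exponents for a special class of \emph{circle} endomorphisms,
under a forcing which winds around the fiber. That mechanism is not
available for interval maps. As far as we know, it has remained open
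whether Viana's theorem has a counterpart over rotations, for any class of
forcing functions.

Here we prove such a counterpart for \emph{every Diophantine rotation} and
\emph{almost every real analytic forcing}. It holds at Viana's parameters
and also at \emph{almost every non-regular parameter}.

Our starting point is the method of Ara\'ujo and Pacifico \cite{AP} for
maps with infinitely many critical points. They bound the measure of the
set of points with a prescribed sequence of deep returns. From this they
deduce an exponential moment bound for the total depth of the returns of a
Lebesgue typical orbit. Their argument requires \emph{every} critical
orbit to recur slowly. The map \eqref{eq:skew} has a circle of critical
points, whose images may cross that circle, so we cannot require this.
Instead we prove the exponential moment bound with an explicit penalty for
the bad critical orbits. We then use the same bound to show that bad
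critical orbits are sparse. The two statements are proved together, by
induction on the time scale.

Some other ingredients are also borrowed. Binding to the critical orbit
comes from \cite{BC}. Condition (WR) below and the sum in \eqref{eq:size}
come from Tsujii \cite{Ts}. The induction is in the spirit of multiscale
analysis \cite{FS}. Varying the sampling function to gain independence is
a known device for quasi-periodic Schr\"odinger operators \cite{Cha,Chu}.
The construction of the measure in Section~\ref{sec:fast} uses hyperbolic
times \cite{Al,ABV}; see \cite{AS} for a general passage from positive
fiber exponents to invariant measures.

The results are stated in
Subsections~\ref{sec:statement} to~\ref{sec:cont}, and
Section~\ref{sec:idea} outlines the argument. Section~\ref{sec:aux}
collects what is inherited from the unforced map. The exponential moment
bound is proved in Section~\ref{sec:returns}, and the induction is carried
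out in Section~\ref{sec:exclusion}. The theorems are deduced in
Sections~\ref{sec:slow} and~\ref{sec:fast}, and the corollaries in
Section~\ref{sec:uniform}.

\subsection{Statement of the results}\label{sec:statement}

Let $f(x)=a-x^2$ with $0<a<2$, and write $c_i=f^i(0)$. Fix
$I=[-\xi,\xi]$ with $a<\xi<(1+\sqrt{1+4a})/2$. Then $\xi<2$, and $f$ maps
$I$ into its interior. For $\de>0$ the \emph{depth} of a point is
\[
r(x)=r_\de(x)=\max\{0,\log(\de/|x|)\}\in[0,\infty].
\]
We call $a$ \emph{admissible} if it satisfies the Collet--Eckmann and weak
regularity conditions
\[
\text{(CE)}\quad\liminf_{n\to\infty}\frac1n\log|(f^n)'(c_1)|>0,
\qquad
\text{(WR)}\quad\lim_{\de\to0}\limsup_{n\to\infty}
\frac1n\sum_{i=1}^nr_\de(c_i)=0.
\]
Every Misiurewicz parameter $a<2$ is admissible. So is Lebesgue almost
every non-regular parameter. Indeed, for almost all of them (CE) holds
\cite{AM1}, and the critical value is in the basin of the absolutely
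continuous invariant measure and has the same Lyapunov exponent as that
measure \cite{AM2}. These last two properties imply (WR).

We use the following known facts.

\begin{theorem}\label{th:known}
Assume that $a$ satisfies {\rm(CE)}.
\begin{enumerate}
\item \cite{NS,PRS} There is $\lambda\in(0,1)$ such that
$\int\log|f'|\,d\nu\ge2\lambda$ for every $f$-invariant probability
measure $\nu$ on $I$.
\item \cite{MS} There is a compact interval $V\subset I$, with $0$ in its
interior, such that every non-degenerate interval $J\subset I$ has an
iterate $f^j(J)$, $j\ge1$, whose interior contains $V$.
\end{enumerate}
\end{theorem}

Item (2) holds because $f$ has no wandering intervals and no non-repelling
cycles, and is finitely renormalizable, with last renormalization
topologically exact on its core.

We also use the \emph{Koebe principle} \cite{MS} in the following form.
Suppose that a composition of maps $x\mapsto\mathrm{const}-x^2$ sends an
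interval diffeomorphically onto $(y-2s,y+2s)$. Then its derivative varies
by a factor of at most $9$ on the preimage of $(y-s,y+s)$ in that
interval.

Let $\bS=\bR/\bZ$ and let $\omega$ be Diophantine, that is,
$\mathrm{dist}(j\omega,\bZ)\ge c|j|^{-d}$ for some $c,d>0$ and all
$j\ne0$. We consider the maps of $\bS\times I$ given by
\[
F(\theta,x)=F_{\alpha,s}(\theta,x)
=\big(\theta+\omega,\ a+s+\alpha\Phi(\theta)-x^2\big),
\qquad|s|\le\alpha,
\]
for small $\alpha>0$, and we write $F^n(\theta,x)=(\theta+n\omega,x_n)$.
The forcing is $\Phi=\psi+\vfi$. Here $\psi$ is \emph{any} Lipschitz
function, and
\[
\vfi(\theta)=\sum_{k\ge0}\sigma_k
\big(X_k\cos2\pi k\theta+Y_k\sin2\pi k\theta\big)
\]
with independent standard Gaussian variables $X_k,Y_k$. We assume that
\begin{equation}\label{eq:sigma}
\sum_kk\sigma_k<\infty\qquad\text{and}\qquad\inf_ke^{\rho k}\sigma_k>0,
\end{equation}
where $\rho=\rho(a)>0$ is defined in \eqref{eq:constants}. The choice
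$\sigma_k=e^{-\rho k}$ makes $\vfi$ real analytic. The coefficients are
drawn once, and the same map $F$ is then iterated forever.

In all the statements below $a$ is admissible, and $\omega$, $\psi$ and
$(\sigma_k)$ are fixed as above.

\subsection{Positive exponents and absolutely continuous invariant
measures}

\begin{maintheorem}\label{thm:A}
For almost every $\vfi$ there is $\alpha_0>0$ such that the following
holds for all $0<\alpha<\alpha_0$ and all $|s|\le\alpha$.
\begin{enumerate}
\item The map $F_{\alpha,s}$ has a unique absolutely continuous invariant
probability measure $\mu_{\alpha,s}$. It is ergodic, and its basin has
full Lebesgue measure in $\bS\times I$.
\item For Lebesgue almost every $(\theta,x)\in\bS\times I$,
\[
\lim_{n\to\infty}\frac1n\log\Big|\frac{\partial x_n}{\partial x}\Big|
=\chi_{\alpha,s}:=\int\log|2x|\,d\mu_{\alpha,s}\ge\frac\lambda2.
\]
\end{enumerate}
\end{maintheorem}

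Once $\Phi$ is chosen, no small amplitude is excluded. So the
two-parameter family has an \emph{open} set of chaotic parameters, which
never happens in the unforced family.

\begin{remark}
Some forcing functions must be excluded: the conclusion fails for constant
$\Phi$, because regular parameters are dense. Our proof uses infinitely
many harmonics. It does not decide the case of a prescribed function such
as $\sin2\pi\theta$.
\end{remark}

\subsection{Exponential control of recurrence}

Theorem~\ref{thm:A} rests on the following estimate.

\begin{maintheorem}\label{thm:B}
For almost every $\vfi$ and every $\iota>0$ there are
$\de,\kappa,\alpha_0>0$ with the following property. If
$0<\alpha<\alpha_0$ and $|s|\le\alpha$, then for almost every $\theta$
there is $C(\theta)$ such that
\[
\Leb\Big\{x\in I:\sum_{i=0}^{n}r_\de(x_i)>\iota n\Big\}
\le C(\theta)e^{-\kappa n}\qquad\text{for all }n\ge1.
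\]
\end{maintheorem}

\subsection{Statistical stability and prevalence}\label{sec:cont}

Let $\mu_a$ be the absolutely continuous invariant probability measure of
$f$. Our estimates are uniform in $\alpha$ and $s$, and this gives the
next result.

\begin{maincorollary}\label{cor:C}
For almost every $\vfi$, as $\alpha\to0$ with $|s|\le\alpha$, the measure
$\mu_{\alpha,s}$ converges weakly to $\Leb\times\mu_a$, and
$\chi_{\alpha,s}$ converges to $\int\log|f'|\,d\mu_a$.
\end{maincorollary}

A subset of a separable Fr\'echet space is \emph{prevalent} if it contains
a Borel set all of whose translates have full measure for one Borel
probability measure \cite{HSY}. Let $\mathcal A_h$ be the Banach space of
real functions on $\bS$ which extend holomorphically to
$|\mathrm{Im}\,\theta|<h$ and continuously to the closed strip.

\begin{maincorollary}\label{cor:D}
The functions $\Phi$ which satisfy the conclusions of Theorems~\ref{thm:A}
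and~\ref{thm:B} and of Corollary~\ref{cor:C} are prevalent in $C^r(\bS)$
for $r=1,2,\dots,\infty$, and in $\mathcal A_h$ for $0<h<\rho/2\pi$.
\end{maincorollary}

\section{Idea of the proof}\label{sec:idea}

Along a fiber, the dynamics is a composition of maps $f_n=f+b_n$, where
\begin{equation}\label{eq:b}
b_n=s+\alpha\Phi(\theta+n\omega).
\end{equation}
In Sections~\ref{sec:aux} and~\ref{sec:returns}, $b=(b_n)_{n\in\bZ}$ is an
\emph{arbitrary} sequence with $|b_n|\le\ep$. An \emph{orbit} is a
sequence in $I$ with $x_{n+1}=f_n(x_n)$. We write
$f_k^n=f_{n-1}\circ\dots\circ f_k$. The critical orbit born at time $k$ is
$v^k_n=f_k^n(0)$.

A \emph{block} is an interval of integers $B=[k,k+p)$, and $|B|=p$ is its
length. We set
\[
R(B)=\sum_{i=1}^pr(v^k_{k+i}),
\qquad
\Delta(B)=\max\sum_{j}\big(R(B_j)-2\eta|B_j|\big).
\]
The maximum is over all families of disjoint blocks $B_j\subset B$,
including the empty family, and $\eta$ is fixed below. Both quantities
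depend only on the restriction of $b$ to $B$. We call
$\Delta(B)\in[0,\infty]$ the \emph{defect} of $B$.

Suppose that $x_n$ is near $0$, and consider the image of the interval of
monotonicity of $f_0^n$ around $x_0$. If its endpoints are far from $0$,
then the return is improbable. Otherwise we charge the return to one of
the endpoints, which lies on a critical orbit. This bounds the exponential
moment of $\sum r(x_i)$ in terms of the defect.

In the other direction, suppose that we know all but a few values of $b$
on a bounded number of blocks of length at most $t$. Each unknown value
can still fluctuate by $\ep e^{-O(\rho t)}$. Integrating over an unknown
$b_u$ makes the point $x_{u+1}$ Lebesgue distributed, at a small
exponential cost. We can therefore cut a critical orbit into a bounded
number of pieces with small total defect, and treat each piece as a
Lebesgue typical orbit. The probability that many disjoint blocks are bad
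is then so small that it can be summed over a fine net of parameters
$(\theta,\alpha,s)$.

The following constants depend only on $\lambda$:
\begin{equation}\label{eq:constants}
\begin{gathered}
\eta=\frac\lambda{40},\qquad\beta=\frac\eta{400},\qquad
m=\Big\lceil\frac{88}\eta\Big\rceil,\qquad
K=\text{the least power of $2$ with }K\ge400m,\\
K_1=\frac{100(K+m)}\eta,\qquad\rho=\frac\eta{800\,mK_1}.
\end{gathered}
\end{equation}
Let $N(\de)$ be the least $i\ge1$ such that $f^i([-\de,\de])$ meets
$[-\de,\de]$, and put
\[
\kappa=\kappa(\de)=N(\de)^{-1/2}
+2\sup_{p\ge1}\frac1p\sum_{i=1}^pr_\de(c_i).
\]
Since $c_i\neq0$ for all $i\ge1$, we have $N(\de)\to\infty$ as $\de\to0$.
Together with (WR) this gives $\kappa(\de)\to0$.

We take any sufficiently small $\de$, so that in particular
$\kappa\le\eta/100$. \emph{Afterwards $\ep$ is taken small enough,
depending on $\de$.} The letter $C_\de$ denotes constants which may depend
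on $a$ and $\de$, but not on $\ep$ or $b$.

\section{Auxiliary lemmas}\label{sec:aux}

\begin{lemma}\label{le:robust}
The following holds for small $\ep$.
\begin{enumerate}
\item Every orbit satisfies, for $k\le n$,
\[
\log|(f_k^n)'(x_k)|\ge\lambda(n-k)-\sum_{i=k}^{n-1}r(x_i)-C_\de.
\]
\item Two visits of an orbit to $[-\de,\de]$ are at least $N(\de)$
iterates apart.
\item For each $\zeta>0$ there is $L(\zeta)$ with the following property,
for $\ep$ small depending on $\zeta$. Every interval $J\subset I$ with
$|J|\ge\zeta$ has an integer $1\le j\le L(\zeta)$ such that
$f_k^{k+j}(J)\supset V$ for all $k$ and all $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h_\de(x)=\log(2\max\{|x|,\de\})=\log|2x|+r(x)$ is
continuous. Its integral is at least $2\lambda$ for every $f$-invariant
probability measure. Hence there is $q$ such that
$\sum_{i<q}h_\de(f^i(x))>3\lambda q/2$ for all $x\in I$. For small $\ep$,
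the sum of $h_\de$ over any $q$ consecutive points of an orbit is then at
least $\lambda q$. This gives (1).

Item (2) follows by continuity. For (3), choose finitely many intervals
such that every $J$ contains one of them. Apply Theorem~\ref{th:known}(2)
to each, and use continuity again.
\end{proof}

Let $D_p=\prod_{i=1}^{p-1}|2c_i|$, and define
\[
p_0=\min\{p:D_p\ge\ep^{\beta-1}\},\qquad
p_1=\min\{p:D_p\ge\ep^{3\beta-1}\}.
\]
By (CE) and the inequality $D_{p+1}\le4D_p$, we have
\begin{equation}\label{eq:p}
\tfrac12|\log\ep|\le p_1\le p_0=O(|\log\ep|).
\end{equation}
We say that $k$ is a \emph{deep return} of an orbit if
$x_k^2\le\ep^{1-2\beta}$. In that case $x_{k+1}$ belongs to
\[
J_\ep=[a-2\ep^{1-2\beta},\,a+2\ep^{1-2\beta}].
\]

\begin{lemma}[Binding to the unforced critical orbit]\label{le:binding}
The following holds for small $\ep$.
\begin{enumerate}
\item $R(B)\le\kappa|B|$ whenever $|B|\le p_0$.
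\item If $x_{k+1}\in J_\ep$, then none of $k+1,\dots,k+p_1$ is a deep
return, and $\sum_{i=1}^pr(x_{k+i})\le\kappa p$ for $p\le p_1$. Moreover
$|(f_{k+1}^{k+p_1})'|\ge\ep^{3\beta-1}/2$ on $J_\ep$.
\item If $f_k^{k+p_0}$ is monotone between $0$ and $x_k$, then $k$ is a
deep return.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_i=|x_{k+i}-c_i|$, and suppose that $e_1\le u$, where $u\ge\ep$.
From $e_{i+1}\le e_i(2|c_i|+e_i)+\ep$ we get
\[
\frac{e_{i+1}}{D_{i+1}}\le\frac{e_i}{D_i}\Big(1+\frac{e_i}{2|c_i|}\Big)
+\frac u{D_{i+1}}.
\]
Put $C=2\sum_{j\ge1}1/D_j$, which is finite by (CE). Then $e_i\le CuD_i$
as long as $\sum_{j<i}e_j/|c_j|\le1$.

Condition (WR) implies $\log|c_i|=o(i)$. So $|c_i|\ge\ep^{o(1)}$ for
$i\le p_0$, by \eqref{eq:p}. Let $(u,p)$ be either $(\ep,p_0)$ or
$(2\ep^{1-2\beta},p_1)$. In both cases $uD_i\le8\ep^\beta$ for $i\le p$,
and induction on $i$ gives
\begin{equation}\label{eq:bound}
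\sum_{i=1}^p\big|\log|x_{k+i}/c_i|\big|
\le2\sum_{i=1}^p\frac{e_i}{|c_i|}\le\ep^{\beta/2}.
\end{equation}
Since $r(x)$ is a $1$-Lipschitz function of $\log|x|$, items (1) and (2)
follow.

To prove (3), write $y_i=x_{k+i}$, $w_i=v^k_{k+i}$ and
$\ell_i=|y_i-w_i|$. Then $\ell_1=x_k^2$ and $\ell_{i+1}=\ell_i|y_i+w_i|$.
For $1\le i<p_0$ the points $y_i$ and $w_i$ do not have opposite signs, so
$|y_i+w_i|\ge|w_i|$.

Fix a small $\de'>0$. Monotonicity and Lemma~\ref{le:robust}(3) force
$\ell_i<\de'^2$ for $i<p_0-L(\de'^2)$. If in addition $|w_i|>\de'$, then
$|y_i+w_i|\ge(1-\de')|2w_i|$. By Lemma~\ref{le:robust}(2) applied to
$\de'$, at most $1+p_0/N(\de')$ indexes have $|w_i|\le\de'$. Using
\eqref{eq:bound} for the orbit $(w_i)$ we obtain
\[
4\ge\ell_{p_0}\ge x_k^2\cdot\frac{D_{p_0}}2\cdot
(1-\de')^{p_0}\,2^{-p_0/N(\de')-L(\de'^2)-1}.
\]
By \eqref{eq:p}, the product of the last two factors exceeds
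$\ep^{\beta/2}$ if we first take $\de'$ small and then $\ep$ small. Hence
$x_k^2\le8\ep^{1-3\beta/2}\le\ep^{1-2\beta}$.
\end{proof}

\section{Probability of essential returns}\label{sec:returns}

Fix $n\ge0$. A \emph{lap} of $f_0^i$ is a maximal open interval of $\bR$
on which the derivative of $f_0^i$ does not vanish. We ignore the finitely
many $x=x_0\in I$ with $x_i=0$ for some $i\le n$. Let $T_i(x)$ be the lap
of $f_0^i$ which contains $x$. Let $z_i^-$ and $z_i^+$ be the images under
$f_0^i$ of its left and right endpoints. They may be infinite, and then
their depth is zero. The \emph{essential depth} at time $i$ is
\[
g_i(x)=\max\big\{0,\ r(x_i)-\max\{r(z_i^-),r(z_i^+)\}\big\}.
\]
The number $U=\min\{\de,|z_i^-|,|z_i^+|\}$ depends only on the lap. If
$g_i(x)>0$, then $|x_i|=Ue^{-g_i(x)}$, and therefore $f_0^i(T_i(x))$
contains $(-U,U)$.

The next two statements are our versions of the main estimates of
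\cite{AP}. They need no information on the critical orbits of the
sequence $b$.

\begin{lemma}[Essential returns with prescribed depths]\label{le:prob}
Let $0\le i_1<\dots<i_q\le n$ and $\gamma_1,\dots,\gamma_q\ge5$. Then
$X=\{x\in I:g_{i_j}(x)\ge\gamma_j\text{ for all }j\}$ satisfies
\[
\Leb(X)\le6\prod_{j=1}^q720\,e^{-\gamma_j}.
\]
\end{lemma}

\begin{proof}
Let $\cT_j$ be the set of laps of $f_0^{i_j}$ which meet $X$. For
$T\in\cT_j$, with its number $U$, let $W(T)$ be the part of $T$ mapped by
$f_0^{i_j}$ onto $(-U/40,U/40)$. Let $W'(T)$ be the part mapped onto
$[-2e^{-\gamma_j}U,2e^{-\gamma_j}U]$. Then
$X\cap T\subset W'(T)\subset W(T)$, and the Koebe principle gives
\[
|W'(T)|\le720\,e^{-\gamma_j}|W(T)|.
\]

Let $T_+\in\cT_{j+1}$ be contained in $T\in\cT_j$. We claim that
$W(T_+)\subset W'(T)$. Take $x\in X\cap T_+$ and set
$H=f_0^{i_j}(W(T_+))$, so that $x_{i_j}\in H$. We apply the Koebe
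principle to $f_{i_j}^{i_{j+1}}$. It shows that $f_0^{i_j}(T_+)$ extends
beyond $H$, on each side, by at least $\frac19\cdot\frac{19}2|H|>|H|$.
This interval does not contain $0$. So
$|H|\le|x_{i_j}|\le e^{-\gamma_j}U$, and the claim follows.

Consequently
\[
\sum_{T\in\cT_{j+1}}|W(T)|\le\sum_{T\in\cT_j}|W'(T)|
\le720\,e^{-\gamma_j}\sum_{T\in\cT_j}|W(T)|.
\]
Points outside $[-3,3]$ remain outside it under every $f_n$. Hence
$\sum_{T\in\cT_1}|W(T)|\le6$. Since the sets $W'(T)$ with $T\in\cT_q$
cover $X$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:moment}
$\displaystyle\int_I\exp\Big(\frac12\sum_{i=0}^ng_i(x)\Big)dx
\le C_\de\,e^{\kappa n}$.
\end{corollary}

\begin{proof}
Let $N=N(\de)$ and $G=\lfloor\sqrt N\rfloor\ge5$. By
Lemma~\ref{le:robust}(2), at most $1+n/N$ of the $g_i$ are positive. So
those smaller than $G$ add up to at most $G(1+n/N)$. We sum over the times
and the integer parts of the others, using Lemma~\ref{le:prob}. The
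integral is then at most
\[
6\,e^{G(1+n/N)/2}\Big(1+\sum_{\gamma\ge G}720\,e^{(1-\gamma)/2}\Big)^{n+1}.
\]
For small $\de$ this is bounded by $C_\de e^{n/\sqrt N}$.
\end{proof}

Next we compare the total depth with the essential depth.

\begin{lemma}\label{le:charge}
The total depth $\Sigma=\sum_{i=0}^nr(x_i)$ satisfies
\[
\Sigma\le2\sum_{i=0}^ng_i(x)+4\kappa n+8\Delta([0,n)).
\]
If the orbit has no deep return in $[0,n)$, the last term can be omitted.
\end{lemma}

\begin{proof}
We have $r(x_i)\le g_i+r(z_i^-)+r(z_i^+)$. We estimate $\sum_ir(z_i^-)$;
the other endpoint is treated in the same way.

Call $k<n$ a \emph{cutting time} if $T_{k+1}(x)$ and $T_k(x)$ have
different left endpoints. The new endpoint is then mapped to $0$ by
$f_0^k$. Let $k+p$ be the next cutting time, or $n$ if there is none, and
put $B=[k,k+p)$. Then $z_i^-=v_i^k$ for $k<i\le k+p$, and $f_k^{k+p}$ is
monotone between $0$ and $x_k$. Up to and including the first cutting
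time, $z_i^-$ is infinite. So $\sum_ir(z_i^-)=\sum_BR(B)$, where the
blocks $B$ are disjoint.

By Lemma~\ref{le:binding}(1), the blocks with $p\le p_0$ contribute at
most $\kappa n$. If there is no deep return, then there are no other
blocks, by Lemma~\ref{le:binding}(3). This proves the last assertion.

Now assume that $\Delta=\Delta([0,n))$ is finite, and let $p>p_0$. For
$k<i<k+p$ the points $x_i$ and $v_i^k$ do not have opposite signs, so
$|x_i+v_i^k|\ge2|x_iv_i^k|^{1/2}$. Therefore
\[
4\ge|x_{k+p}-v^k_{k+p}|\ge x_k^2\,
\big|(f_{k+1}^{k+p})'(x_{k+1})\big|^{1/2}
\big|(f_{k+1}^{k+p})'(v^k_{k+1})\big|^{1/2}.
\]
Apply Lemma~\ref{le:robust}(1) to both orbits, and use
$|x_k|\ge\de e^{-r(x_k)}$. This gives
\[
\lambda p\le C_\de+2\sum_{i\in B}r(x_i)+\frac12R(B).
\]
For small $\ep$ we have $C_\de\le\lambda p_0/2$. Hence
$\lambda|B|\le4\sum_{i\in B}r(x_i)+R(B)$.

Let $R_*$ be the sum of $R(B)$ over the blocks with $p>p_0$. Since
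$2\eta=\lambda/20$, the definition of the defect yields
\[
R_*\le\Delta+\frac{4\Sigma+R_*}{20},
\qquad\text{and so}\qquad R_*\le2\Delta+\frac\Sigma4.
\]
Adding the contributions of both endpoints we get
$\Sigma\le\sum_ig_i+2\kappa n+4\Delta+\Sigma/2$, as required.
\end{proof}

For $u<u'$ and $X\subset I$ we define
\[
Z(u,u';X)=\int_X\exp\Big(\frac14\sum_{i=u+1}^{u'}
r\big(f_{u+1}^i(y)\big)\Big)dy.
\]
Let $X(u,u')$ be the set of points $x_{u+1}\in J_\ep$ whose orbit has no
deep return in $[u+1,u')$. Both definitions involve only the restriction
of $b$ to $[u+1,u')$.

\begin{proposition}[Exponential moment of the depth]\label{pr:Z}
For all $u<u'$,
\begin{align}
Z(u,u';I)&\le C_\de\exp\big(2\kappa(u'-u)+2\Delta([u+1,u'))\big),
\label{eq:Z1}\\
Z\big(u,u';X(u,u')\big)&\le C_\de\,\ep^{1-3\beta}e^{2\kappa(u'-u)}.
\label{eq:Z2}
\end{align}
\end{proposition}

\begin{proof}
After a shift of time, \eqref{eq:Z1} follows from Lemma~\ref{le:charge}
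and Corollary~\ref{cor:moment}.

If $u'-u<p_1$, then \eqref{eq:Z2} follows from Lemma~\ref{le:binding}(2)
and $|J_\ep|=4\ep^{1-2\beta}$. Otherwise, the same lemma bounds the total
depth before time $u+p_1$ by $\kappa p_1$. It also shows that
$y\mapsto f_{u+1}^{u+p_1}(y)$ is injective on $J_\ep$, and that this change
of variable costs a factor of at most $2\ep^{1-3\beta}$. From time $u+p_1$
on we use Corollary~\ref{cor:moment} and the last assertion of
Lemma~\ref{le:charge}.
\end{proof}

\section{Exclusion of forcing functions}\label{sec:exclusion}

In this section and the next, $t$ and $\tau$ range over $2,4,8,\dots$. A
block $B$ is \emph{$t$-bad} if $|B|\le t$ and $R(B)\ge\eta t$. We want the
sequence $b$ to satisfy, for every $t$, the condition
\begin{itemize}
\item[$(S_t)$] no block of length $t^4$ contains $m$ disjoint $t$-bad
blocks.
\end{itemize}
By Lemma~\ref{le:binding}(1), there are no $t$-bad blocks at all when
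$t\le p_0$.

\begin{lemma}\label{le:defect}
Let $t'>0$, and suppose that $(S_\tau)$ holds for all $\tau<t'$. Consider
disjoint blocks inside a block of length $n$. If none of them contains a
$\tau$-bad block with $\tau\ge t'$, then the sum of their defects is at
most $4\eta m(t'+2n/p_0^3)$.
\end{lemma}

\begin{proof}
Only sub-blocks with $R(B)>2\eta|B|$ contribute to the defects. Such a $B$
has finite $R(B)$, since otherwise it would be $\tau$-bad for all large
$\tau$. Let $\tau$ be the largest power of $2$ with $\eta\tau\le R(B)$.
Then $R(B)<2\eta\tau$ and $|B|<\tau$. So $B$ is $\tau$-bad, and
$p_0<\tau<t'$.

We can choose at most $1+2n/\tau^4$ blocks of length $\tau^4$ so that
each sub-block of length at most $\tau$ lies in one of them. Hence the sum
of the defects is at most
\[
\sum_{p_0<\tau<t'}2\eta\tau\cdot m\,(1+2n/\tau^4)
\le4\eta m(t'+2n/p_0^3).\qedhere
\]
\end{proof}

The Diophantine condition and the lower bound in \eqref{eq:sigma} are used
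only in the next lemma.

\begin{lemma}[Remaining randomness]\label{le:gauss}
Let $E\subset[0,t^4)$ be a union of $m$ disjoint blocks of length at most
$t$, and let $n\in E$. Given the values $\vfi(\theta+j\omega)$ for
$j\in E\setminus\{n\}$, the conditional standard deviation of
$\vfi(\theta+n\omega)$ is at least $e^{-\rho mt-o(t)}$. The term $o(t)$ is
uniform in $\theta$, $E$ and $n$.
\end{lemma}

\begin{proof}
Write $\theta_j=\theta+j\omega$ and consider
\[
Q(z)=\prod_{j\in E\setminus\{n\}}
\frac{\sin^2\pi(z-\theta_j)}{\sin^2\pi(\theta_n-\theta_j)}.
\]
This is a real trigonometric polynomial of degree less than $mt$. It
equals $1$ at $\theta_n$ and vanishes at the other $\theta_j$.

We first show that $\|Q\|_\infty\le e^{o(t)}$. Choose $A\ge1$, depending
only on $\omega$, such that $|2\sin\pi j\omega|\ge t^{-A}$ for
$0<|j|\le t^4$. The function
\[
h(z)=\max\{\log|2\sin\pi z|,\,-A\log t\}
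\]
has total variation $O(\log t)$ and integral $O(1/t)$. Since $\omega$ is
Diophantine, $p$ consecutive points of any orbit of the rotation have
discrepancy $O(p^{-\vartheta})$, for some $\vartheta\in(0,1)$. By Koksma's
inequality, the sum of $h$ over at most $t$ consecutive points is
$O(t^{1-\vartheta}\log t)$; see \cite[Chapter 2]{KN} for both facts. We
apply this to each of the $m$ blocks. Omitting the term $j=n$ costs
$O(\log t)$. Thus
\[
\frac12\log Q(z)\le\sum_{j\in E\setminus\{n\}}h(z-\theta_j)
-\sum_{j\in E\setminus\{n\}}h(\theta_n-\theta_j)=o(t).
\]

Now write $Q(z)=\sum_k\sigma_k(q_k\cos2\pi kz+q_k'\sin2\pi kz)$, with
$q_0'=0$. By Parseval's identity and \eqref{eq:sigma}, the vector
$\mathbf q=(q_k,q_k')_k$ has $\ell^2$ norm at most $e^{\rho mt+o(t)}$. Any
linear combination $\vfi(\theta_n)-\sum_{j\ne n}d_j\vfi(\theta_j)$ is a
linear form in $(X_k,Y_k)_k$ which takes the value $1$ at $\mathbf q$. By
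the Cauchy--Schwarz inequality, its variance is at least
$\|\mathbf q\|^{-2}$. The conditional variance is the minimum of these
variances.
\end{proof}

Fix an integer $M\ge1$. Let $\Omega_M$ be the event that
$\|\Phi\|_\infty+\mathrm{Lip}(\Phi)\le M$, and set
\[
\Pi_\ep=\big\{(\theta,\alpha,s):\ \theta\in\bS,\
\ep/4\le M\alpha\le\ep/2,\ |s|\le\ep/2\big\}.
\]
On $\Omega_M$, every parameter in $\Pi_\ep$ gives a sequence \eqref{eq:b}
with $|b_n|\le\ep$.

\begin{proposition}[Bad critical orbits are sparse]\label{pr:sparse}
For small $\ep$, the following holds on $\Omega_M$ outside an event of
probability at most $2\sqrt\ep$. For every parameter in $\Pi_\ep$, the
sequence \eqref{eq:b} satisfies $(S_t)$ for all $t$.
\end{proposition}

\begin{proof}
Suppose that $\Omega_M$ occurs, and that $t$ is the least scale at which
$(S_t)$ fails for some parameter in $\Pi_\ep$. Then $t>p_0$. We show that,
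for each such $t$, this is contained in an event of probability at most
$e^{-t}$. The proposition follows by summing over $t$ and using
\eqref{eq:p}. Note that $t$ is as large as we wish when $\ep$ is small.

\smallskip
\emph{Step 1: reduction to a net.} Translating $\theta$, we may assume
that the $m$ disjoint $t$-bad blocks $B_1,\dots,B_m$ lie in $[0,t^4)$.
Take an $e^{-3t}$-dense subset of $\Pi_\ep$ with $O(e^{9t})$ points, and
move the parameter to a nearest point of this net.

Each $b_n$ changes by $O(e^{-3t})$. So the first $t$ points of each
critical orbit move by $O(4^te^{-3t})$. The function $\min\{r,\eta t\}$
has Lipschitz constant $e^{\eta t}/\de$. Before the move, its sum along
the critical orbit of each $B_j$ is at least $\eta t$. After the move we
therefore have $R(B_j)\ge\eta t-1$.

Now fix a point of the net and disjoint blocks
$B_1,\dots,B_m\subset[0,t^4)$ of length at most $t$. There are
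$O(e^{9t}t^{5m})$ choices. Let $\mathcal E$ be the event that $\Omega_M$
occurs, that $b$ satisfies $(S_\tau)$ for all $\tau<t$, and that
$R(B_j)\ge\eta t-1$ for all $j$. Since $m\eta/8\ge11$, it suffices to prove
\begin{equation}\label{eq:goal}
\mathbb P(\mathcal E)\le e^{-m\eta t/8}.
\end{equation}

\smallskip
\emph{Step 2: cutting a critical orbit.} Let $B=[k,k+p)$ be one of the
blocks, and write $x_n=v^k_n$. Given $P\subset B$ with $k\in P$, and given
$u\in P$, let $u'$ denote the next element of $P\cup\{k+p\}$. Put
\[
X_u=X(u,u')\quad\text{if }t\le K_1|\log\ep|,
\qquad X_u=I\quad\text{otherwise}.
\]
We claim that on $\mathcal E$ there is such a set $P$, with $\#P\le4K_1$,
for which $x_{u+1}\in X_u$ for all $u\in P$ and
\begin{equation}\label{eq:product}
\prod_{u\in P}\ep^{-1}Z(u,u';X_u)\le e^{\eta t/12}.
\end{equation}

Suppose first that $t\le K_1|\log\ep|$. Let $P$ be the set of deep returns
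of the orbit in $B$. It contains $k$, because $x_k=0$, and
$x_{u+1}\in X_u$ by construction. By Lemma~\ref{le:binding}(2) and
\eqref{eq:p},
\[
\#P\le1+t/p_1\le4t/|\log\ep|\le4K_1.
\]
By \eqref{eq:Z2}, the product in \eqref{eq:product} is at most
\[
C_\de^{4K_1}e^{12\beta t+2\kappa t}\le C_\de^{4K_1}e^{0.05\,\eta t}.
\]

Suppose now that $t>K_1|\log\ep|$. Let $t'=t/K$, so that $t'^4\ge t$. By
$(S_{t'})$, the block $B$ does not contain $m$ disjoint $t'$-bad blocks.
Hence some set of fewer than $m$ points meets all the $t'$-bad blocks
inside $B$. To find it, repeatedly select the smallest last element of a
block not yet met.

Let $P$ consist of these points and of the points $k+jt'$, $j\ge0$, which
lie in $B$. Then $\#P\le K+m\le4K_1$. The blocks $[u+1,u')$ are shorter
than $t'$ and contain no $t'$-bad block. So they contain no $\tau$-bad
block with $\tau\ge t'$. By Lemma~\ref{le:defect} and the choice of $K$,
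their defects add up to at most $\eta t/50$. Moreover
$\ep^{-(K+m)}\le e^{\eta t/100}$, by the choice of $K_1$. By
\eqref{eq:Z1}, the product in \eqref{eq:product} is at most
\[
C_\de^{K+m}e^{\eta t/100+2\kappa t+\eta t/25}
\le C_\de^{K+m}e^{0.07\,\eta t}.
\]
Since $t$ is large, \eqref{eq:product} holds in both cases.

\smallskip
\emph{Step 3: integration.} Fix a possible set $P_j$ for each $B_j$. There
are at most $(t+1)^{4K_1m}$ choices. Write $E=\bigcup_jB_j$ and
$P_*=\bigcup_jP_j$. We bound the probability that $\mathcal E$ occurs and
that these particular sets have the properties stated in Step~2.

Condition on the values of $b$ on $E\setminus P_*$. These determine the
sets $X_u$ and the left hand side of \eqref{eq:product}. So we may assume
that they are bounded by $\ep$ and that \eqref{eq:product} holds for each
block. Otherwise the conditional probability is zero.

For a Gaussian vector, conditioning on fewer coordinates can only increase
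a conditional variance. Recall that $\alpha\ge\ep/4M$. By
Lemma~\ref{le:gauss} and the chain rule for densities, the conditional
density of $(b_u)_{u\in P_*}$ is at most
\[
\big(\ep^{-1}e^{2\rho mt}\big)^{\#P_*}\le\ep^{-\#P_*}e^{m\eta t/100}.
\]
The last inequality is the reason for our choice of $\rho$.

In each block we replace the variables $b_u$, $u\in P_j$, by
$x_{u+1}=a+b_u-x_u^2$. This change of variables is triangular, with
Jacobian $1$. In the new variables
\[
R(B_j)=\sum_{u\in P_j}\sum_{i=u+1}^{u'}r\big(f_{u+1}^i(x_{u+1})\big),
\]
and each inner sum depends on just one of them. The indicator function of
$\{R(B_j)\ge\eta t-1\}$ is at most $\exp\frac14(R(B_j)-\eta t+1)$.
Integrating over $\prod_uX_u$, we bound the conditional probability by
\[
e^{m\eta t/100}\,e^{-m(\eta t-1)/4}\prod_{u\in P_*}\ep^{-1}Z(u,u';X_u)
\le e^{m/4}e^{-0.15\,m\eta t}.
\]
Summing over the choices of the sets $P_j$ gives \eqref{eq:goal}.
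\end{proof}

\section{Slow recurrence to the critical set}\label{sec:slow}

We apply Proposition~\ref{pr:sparse} with $\ep=2^{-l}$, and use the
Borel--Cantelli lemma. We do this for every $M$ and for every sufficiently
small $\de$ of the form $1/j$. By \eqref{eq:sigma}, almost every $\vfi$
belongs to some $\Omega_M$. Every small $\alpha$ satisfies
$\ep/4\le M\alpha\le\ep/2$ for some $\ep=2^{-l}$. So almost every $\vfi$
has the following property.
\begin{itemize}
\item[$(*)$] For each such $\de$, if $\alpha$ is small enough and
$|s|\le\alpha$, then the sequence \eqref{eq:b} satisfies $(S_t)$ for all
$\theta$ and all $t$.
\end{itemize}
From now on we use only $(*)$, and the forcing is fixed.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\de$ with $20\kappa(\de)\le\iota$, and fix $\alpha$ and $s$ as in
$(*)$. Let $\Theta_t$ be the set of $\theta$ for which some $t$-bad block
starts at time $0$. By $(S_t)$, for every $\theta$ at most $mt$ of the
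points $\theta+k\omega$ with $0\le k\le t^4-t$ lie in $\Theta_t$.
Integrating over $\theta$ gives $\Leb(\Theta_t)\le2m/t^3$.

Hence the set of $\theta$ for which a $t$-bad block starts in $[0,t^2)$
has measure at most $2m/t$. This is summable over the powers of $2$. So
for almost every $\theta$ and all large $n$, the block $[0,n)$ contains no
$t$-bad block with $t\ge\sqrt n$. For these $\theta$ and all large $n$,
Lemma~\ref{le:defect} gives
\[
\Delta([0,n))\le4\eta m(\sqrt n+2n/p_0^3)\le\kappa n,
\]
provided that $\ep$ is small. By \eqref{eq:Z1},
\[
\int_I\exp\Big(\frac14\sum_{i=0}^nr(x_i)\Big)dx\le C_\de e^{4\kappa n}.
\]
Chebyshev's inequality now shows that
$\{x:\sum_{i=0}^nr(x_i)>20\kappa n\}$ has measure at most
$C_\de e^{-\kappa n}$.
\end{proof}

In particular, by the Borel--Cantelli lemma,
\begin{equation}\label{eq:slow}
\limsup_{n\to\infty}\frac1n\sum_{i=0}^{n-1}r(x_i)\le20\kappa
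\qquad\text{for Lebesgue almost every }(\theta,x).
\end{equation}

\section{Fast expansion and the physical measure}\label{sec:fast}

Here we deduce Theorem~\ref{thm:A} from \eqref{eq:slow}. Call $n\ge1$ a
\emph{hyperbolic time} for $(\theta,x)$ if
\[
\sum_{i=k}^{n-1}r(x_i)\le\frac\lambda4(n-k)
\qquad\text{for all }0\le k<n.
\]
Working backwards from any time $n_*$, we can cover the non-hyperbolic
times in $[1,n_*]$ by disjoint intervals $(k,n]$ for which this inequality
fails. So their number is at most $(4/\lambda)\sum_{i<n_*}r(x_i)$. By
\eqref{eq:slow}, for almost every point the hyperbolic times have lower
density at least $1-80\kappa/\lambda>1/2$.

\begin{lemma}\label{le:hyp}
There is $\zeta=\zeta(\de)>0$ with the following property. If $n$ is a
hyperbolic time for $(\theta,x)$, then $f_0^n$ maps an interval
$W_n\ni x$ diffeomorphically onto $(x_n-\zeta,x_n+\zeta)\subset I$, with
distortion at most $9$. Moreover $|W_n|\le C_\de e^{-3\lambda n/4}$.
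\end{lemma}

\begin{proof}
Let $d_i$ be the distance from $x_i$ to the boundary of $f_0^i(T_i(x))$,
so that $d_0=\infty$. With $\ell=\min\{d_i,|x_i|\}$ we have
$d_{i+1}\ge\ell(2|x_i|-\ell)$. Therefore
\[
\frac1{d_{i+1}}\le\frac1{|2x_i|}\Big(\frac1\ell+\frac1{2|x_i|-\ell}\Big)
\le\frac1{|2x_i|}\Big(\frac1{d_i}+\frac2{|x_i|}\Big).
\]
We iterate this inequality. Then we use Lemma~\ref{le:robust}(1), the
bound $|x_k|\ge\de e^{-r(x_k)}$ and the definition of hyperbolic time:
\begin{equation}\label{eq:size}
\frac1{d_n}\le\sum_{k<n}\frac2{|x_k|\,|(f_k^n)'(x_k)|}
\le C_\de\sum_{k<n}e^{-\lambda(n-k)/2}.
\end{equation}
So $d_n\ge2\zeta$ for some $\zeta=\zeta(\de)>0$. Since $x_n$ lies within
$\ep$ of $f(I)$, we may reduce $\zeta$ so that
$(x_n-\zeta,x_n+\zeta)\subset I$. The Koebe principle and
Lemma~\ref{le:robust}(1) give the remaining assertions.
\end{proof}

\begin{lemma}\label{le:erg}
For small $\alpha$, every measurable set $A$ of positive Lebesgue measure
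with $F(A)\subset A$ contains $\bS\times V$ up to a null set.
\end{lemma}

\begin{proof}
Let $A_\theta$ be the fiber of $A$ over $\theta$, and set
$\Gamma_q=\{\theta:\Leb(V\setminus A_\theta)<1/q\}$. Choose
$(\theta,x)\in A$ such that $x$ is a density point of $A_\theta$, the
hyperbolic times have lower density at least $1/2$, and the orbit of
$\theta$ visits each $\Gamma_q$ with frequency $\Leb(\Gamma_q)$.

By Lemma~\ref{le:hyp}, the measure of
$(x_n-\zeta,x_n+\zeta)\setminus A_{\theta+n\omega}$ tends to zero along
the hyperbolic times. The fiber maps are $4$-Lipschitz. So, by
Lemma~\ref{le:robust}(3), each large hyperbolic time $n$ has some
$1\le j\le L(\zeta)$ with $\theta+(n+j)\omega\in\Gamma_q$. It follows that
$\Leb(\Gamma_q)\ge1/(2L(\zeta))$ for every $q$. Hence
$\Gamma=\bigcap_q\Gamma_q$ has positive measure.

Lemma~\ref{le:robust}(3) applied to $J=V$ gives $j\ge1$ with
$\Gamma+j\omega\subset\Gamma$. The rotation by $j\omega$ is ergodic, so
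$\Gamma$ has full measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\nu$ be normalized Lebesgue measure on $\bS\times I$. Let $H_n$ be
the set of points for which $n$ is a hyperbolic time. Distinct preimages
of a point lie in distinct laps, so their intervals $W_n$ are disjoint
subsets of $[-3,3]$. By Lemma~\ref{le:hyp}, it follows that
$F^n_*(\nu|_{H_n})\le(27/\zeta)\nu$.

Let $\mu$ be an accumulation point of $\frac1n\sum_{i=1}^nF^i_*\nu$. It is
invariant. By the bound on the density of hyperbolic times and Fatou's
lemma, it decomposes as
\begin{equation}\label{eq:split}
\mu=\mu'+\mu'',\qquad0\le\mu'\le(27/\zeta)\nu,\qquad
\mu''\ge0,\qquad\mu''(\bS\times I)\le80\kappa/\lambda.
\end{equation}
So the absolutely continuous part $\mu_{ac}$ of $\mu$ is not zero. The
measure $F_*\mu_{ac}$ is absolutely continuous and is bounded by $\mu$,
hence by $\mu_{ac}$. It has the same mass as $\mu_{ac}$, so $\mu_{ac}$ is
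invariant.

By Lemma~\ref{le:erg}, two forward invariant sets of positive Lebesgue
measure cannot be disjoint. Thus the normalization of $\mu_{ac}$ is
ergodic, and its basin has full Lebesgue measure. It is therefore the only
absolutely continuous invariant probability measure, and it equals $\mu$.
This proves (1).

By \eqref{eq:slow} and the ergodic theorem,
\begin{equation}\label{eq:ui}
\int r_\de(x)\,d\mu\le20\kappa(\de).
\end{equation}
Hence $\log|2x|$ is $\mu$-integrable. By Lemma~\ref{le:robust}(1), its
integral is at least $\lambda-20\kappa\ge\lambda/2$. The limit in (2)
holds $\mu$-almost everywhere. Discard the null set of orbits which meet
$\{x=0\}$. Then the set where the limit holds and its complement are both
forward invariant. By Lemma~\ref{le:erg}, the limit holds Lebesgue almost
everywhere.
\end{proof}

\section{Uniformity of the constants}\label{sec:uniform}

The constants in \eqref{eq:constants}, and $\rho$ in particular, do not
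depend on $\de$. The constants $\kappa$ and $\zeta$ depend on $\de$, but
not on $\alpha$ or $s$. So for each $\de$ allowed in $(*)$, the measure
$\mu_{\alpha,s}$ satisfies \eqref{eq:split} and \eqref{eq:ui}, with the
same constants, for all sufficiently small $\alpha$.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $\mu_*$ be an accumulation point of $\mu_{\alpha,s}$ as $\alpha\to0$.
It is invariant under $F_0(\theta,x)=(\theta+\omega,f(x))$. By
\eqref{eq:split}, its singular part has mass at most
$80\kappa(\de)/\lambda$ for arbitrarily small $\de$. So $\mu_*$ is
absolutely continuous.

The sequence $b\equiv0$ has no bad blocks, by the definition of $\kappa$.
Hence Sections~\ref{sec:slow} and~\ref{sec:fast} apply to $F_0$, and its
only absolutely continuous invariant probability measure is
$\Leb\times\mu_a$. This proves the convergence of the measures.

Finally, $\log|2x|=h_\de(x)-r_\de(x)$, where $h_\de$ is continuous. By
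\eqref{eq:ui}, which also holds for $\Leb\times\mu_a$, we get
\[
\limsup_{\alpha\to0}\Big|\chi_{\alpha,s}-\int\log|f'|\,d\mu_a\Big|
\le20\kappa(\de).
\]
Letting $\de\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Take $\sigma_k=e^{-\rho k}$. Then $\vfi$ belongs almost surely to each of
the spaces in the statement. The failure of $(S_t)$ in the block
$[0,t^4)$, for some parameter in a compact set, is a closed condition on
$\Phi$. So $(*)$ defines a Borel set. We have shown that, for every $\psi$
in the space, $\psi+\vfi$ lies in this set almost surely.
\end{proof}

\end{document}
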